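\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\half}{\tfrac12}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title[A fermionic formula for Green functions]{Howe duality over finite fields and a fermionic formula for Green functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

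\begin{document}

\begin{abstract}
We give a combinatorial formula without cancellation for the Green polynomials, and for the generalized Green polynomials, of the symplectic and special orthogonal groups in characteristic different from $2$. It is a sum of products of Gaussian binomial coefficients over chains of partitions which are alternately symplectic and orthogonal, as the groups are in an iterated Howe correspondence. This is the counterpart in types $B$, $C$, $D$ of the Kirillov--Reshetikhin formula for Kostka--Foulkes polynomials.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the values of the characters of finite symplectic and orthogonal groups. A basic reason for studying Howe duality over a finite field $\F_q$ of odd characteristic is that it builds the representations of such a group from those of a smaller group of the other type. It does so by means of the oscillator representation, whose character is explicit \cite{Howe}.

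The effect of this construction on the labels of representations is now understood. A conjecture of A.-M. Aubert, J. Michel and R. Rouquier \cite{AMR} on the unipotent part was proved by S.-Y. Pan \cite{Pan}. S. Kriz \cite{KrizII} showed that the eta correspondence of S. Gurevich and R. Howe \cite{GH}, and its companion the zeta correspondence, add one entry to a Lusztig symbol. In \cite{KrizIII} she iterated them to construct all irreducible representations, and obtained a recursion for the unipotent cuspidal characters. It is natural to ask for a closed formula for the values.

Character values are governed by Green functions and their generalizations, by the work of P. Deligne and G. Lusztig \cite{DL}, Lusztig \cite{L86,L90}, T. Shoji \cite{Sh95} and, for our groups and large $q$, J.-L. Waldspurger \cite{Wa04}. For $\GL_n$ these functions are given by the Kostka--Foulkes polynomials, which have positive combinatorial formulas due to A. Lascoux and M.-P. Sch\"utzenberger \cite{LS} and to A. N. Kirillov and N. Yu. Reshetikhin \cite{KR}. For the other classical groups they are computed by the Lusztig--Shoji algorithm \cite{Sh83,L86}, which is an orthogonalization. Shoji \cite{Sh01} recast it in terms of symmetric functions. Waldspurger \cite{Wa19} found a raising operator formula for the symplectic Jordan types with even parts, and D. Kim \cite{Kim} found a restriction formula. To our knowledge no positive combinatorial formula was known, even for the ordinary Green polynomials. We give one here.

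\vspace{2mm}

To be more specific, let $G$ be a symplectic or special orthogonal group over an algebraically closed field of characteristic $\neq2$. Let $\iota=(\mathcal O_\iota,\mathcal E_\iota)$ and $\kappa=(\mathcal O_\kappa,\mathcal E_\kappa)$ each consist of a unipotent class and an irreducible equivariant local system on it. Suppose that they lie in the same series of the generalized Springer correspondence \cite{L84}, with relative Weyl group of rank $n$. The \emph{generalized Green polynomial} is
\[
K_{\iota\kappa}(t)=\sum_i\big[\mathcal H^{2i}\mathrm{IC}(\overline{\mathcal O}_\iota,\mathcal E_\iota)|_{\mathcal O_\kappa}:\mathcal E_\kappa\big]\;t^{(\dim\mathcal O_\iota-\dim\mathcal O_\kappa)/2-i}.
\]
(For the Springer series of $\SO_{2n}$ we use a variant attached to the full orthogonal group, from which the polynomials of $\SO_{2n}$ are recovered in Subsection \ref{LSsub}.)

In Section \ref{claim} we attach to $\iota$ and $\kappa$ a finite set of \emph{admissible chains} $\bnu=(\nu^0,\nu^1,\dots,\nu^N)$ of partitions. They begin with the Jordan type $\mu$ of $\mathcal O_\kappa$ and are alternately symplectic and orthogonal. Each has an explicit \emph{energy} $E(\bnu)$ and explicit \emph{vacancy numbers} $P^k_j\geq0$. Write $a^k_j$ for the number of pairs of parts of size $j$ in $\nu^k$, and $c_\mu$ for the dimension of the centralizer of an element of $\mathcal O_\kappa$. Our main result is

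\begin{theorem}\label{main}
For every series and all $\iota,\kappa$ in it,
\[
K_{\iota\kappa}(t)=t^{(c_\mu-n)/2}\sum_{\bnu}t^{E(\bnu)}\prod_{k,j}\qbin{P^k_j+a^k_j}{a^k_j}_{t^2},
\]
where $\bnu$ runs over the admissible chains for $\kappa$ of shape $\iota$.
\end{theorem}

Denote the sum over $\bnu$ by $M_{\iota\kappa}(t)$. In the Springer series, $(c_\mu-n)/2$ is the dimension of the Springer fiber $\mathcal B_u$, $u\in\mathcal O_\kappa$. Combining the theorem with \cite{BM} and \cite[Theorem 5.5]{Sh95} gives the following.

\begin{corollary}
Let $G=\Sp_{2n}$ or $\SO_{2n+1}$, and let $\iota,\kappa$ lie in the Springer series. The graded multiplicity of the Weyl group character $\chi_\iota$ in the $\mathcal E_\kappa$-isotypic part of $\sum_iq^iH^{2i}(\mathcal B_u)$ is $M_{\iota\kappa}(q^{-1})$. For every odd $q$, the Green functions of $G(\F_q)$ are
\[
Q_{T_w}(u)=\sum_{\iota,\kappa}Y_\kappa(u)\,\chi_\iota(w)\,M_{\iota\kappa}(q^{-1}),
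\]
where $Y_\kappa$ is the characteristic function of $\mathcal E_\kappa$, with values $\pm1$ on $\mathcal O_\kappa(\F_q)$ and $0$ elsewhere.
\end{corollary}

\noindent{\bf Remark:} The formula was suggested by Howe duality. At a pair of unipotent elements of Jordan types $\mu$ and $\nu$, the oscillator character of a dual pair has absolute value $q^{(\mu,\nu)/2}$, where $(\mu,\nu)=\sum_{i,j}\min(\mu_i,\nu_j)$ \cite{Howe}. The series $Z_\kappa$ of Subsection \ref{symsub} is modeled on a composition of such kernels along a chain of dual pairs, with each class weighted by the inverse order of its centralizer. The ``heights'' which decorate our partitions are designed to record the phases. This explains the definitions, but the proofs do not use it. A geometric relation between the Howe and Springer correspondences is studied in \cite{MQYZ}.

\vspace{2mm}

The proof shows that the right hand side of Theorem \ref{main} satisfies the orthogonality and triangularity conditions which characterize $K_{\iota\kappa}$. Several of its ideas come from elsewhere. Chains of alternately symplectic and orthogonal spaces, and the removal of a first column, go back to H. Kraft and C. Procesi \cite{KP}. Sums like $Z_\kappa$ occur for ordinary quivers in the work of J. Hua \cite{Hua} and T. Hausel \cite{Hausel}, and related orthosymplectic sums occur in physics \cite{CHMZ}. Factoring a fermionic sum into two such series follows S. Mozgovoy \cite{Moz}. Removing the terms with negative vacancy numbers one level at a time, by means of the quantum $Q$-system, is the method of P. Di Francesco and R. Kedem \cite{DK1,DK2}. The new difficulty is that unpaired parts introduce poles into the $Q$-system. Their cancellation, identity \eqref{pole} below, is the central point.

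In Section \ref{background} we recall the generalized Springer correspondence in a form suited to our purpose. In Section \ref{claim} we define the terms of the formula. Section \ref{identity} proves orthogonality and the cancellation of the inadmissible terms. In Section \ref{induction} we prove triangularity and conclude Theorem \ref{main}. Section \ref{example} works out the case of $\Sp_4$.

\section{The classification of unipotent classes and local systems}\label{background}

\subsection{Notation}
For a partition $\nu$, let $\ell(\nu)$ be its length and $\nu'$ its transpose. Write the multiplicity of the part $j$ as $r_j=2a_j+d_j$ with $d_j\in\{0,1\}$, and put
\[
Q_j(\nu)=\sum_i\min(\nu_i,j),\qquad\text{so that}\qquad(\mu,\nu)=\sum_jr_j(\mu)Q_j(\nu).
\]
We work over $\Q(v)$, with $t=v^2$ and $\tau=t^2$. Put $(z)_a=\prod_{0\leq i<a}(1-z\tau^i)$. For every $P\in\Z$ and $a\geq0$, the $q$-binomial theorem gives
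\begin{equation}\label{binom}
\qbin{P+a}{a}:=\frac{(\tau^{P+1})_a}{(\tau)_a}=\sum_{b=0}^a\frac{\tau^{bP}}{(\tau)_{a-b}\prod_{i=1}^b(1-\tau^{-i})}.
\end{equation}

\subsection{Paths and signed partitions}
Let $m\in\half\Z$. Put $\epsilon=0$ if $m\in\Z$, and $\epsilon=1$ otherwise. Call a \emph{level} $j\geq1$ \emph{orthogonal} for $m$ if $j+2m$ is odd, and \emph{symplectic} otherwise.

\begin{definition}
A \emph{path of height $m$} is a partition $\nu$ with $d_j=0$ at the symplectic levels, together with a sequence $h_1,h_2,\dots$ in $m+\Z$ such that
\[
|h_1|\leq\half,\qquad|h_{j+1}-h_j|=d_j,\qquad h_j=m\text{ for large }j.
\]
Its \emph{rank} $n(\nu)$ is defined by $|\nu|=2n(\nu)+\lfloor m^2\rfloor$.

A \emph{signed partition} $\kappa=(\mu,h,g)$ is a path $(\mu,h)$ together with a number $g_j=h_j\pm\half$ for each orthogonal level with $r_j>0$. We require $g_j=(h_j+h_{j+1})/2$ when $r_j$ is odd. At symplectic levels we put $g_j=h_j$.
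\end{definition}

Thus $\nu$ is a symplectic Jordan type if $\epsilon=1$ and an orthogonal one if $\epsilon=0$. The dimension of the centralizer is
\begin{equation}\label{cent}
c_\mu=\half\sum_jr_j\big(Q_j(\mu)+\epsilon\big)-\half\sum_{j\text{ orthogonal}}r_j.
\end{equation}

An unpaired part $j$ of a path is \emph{down} if $h_j=h_{j+1}-1$, and \emph{up} otherwise. Of the other $2a_j$ parts of size $j$, half are declared down and half up. So there are $(\ell(\nu)-m+h_1)/2$ up parts. To a signed partition we attach a bipartition $(\alpha,\beta)$ as follows:
\begin{equation}\label{rows}
\begin{array}{l}
\text{each down part $j$ gives a row $j/2-g_j$ of $\alpha$,}\\
\text{each up part $j$ gives a row $j/2+g_j$ of $\beta$.}
\end{array}
\end{equation}
By induction on $j$ we have $|h_j|,|g_j|\leq j/2$, so these rows are non-negative integers. An unpaired part contributes $(j-h_{j+1}^2+h_j^2)/2$. Hence $|\alpha|+|\beta|=n(\mu)$, and the rank of a path is a non-negative integer. Negating $m$, $h$ and $g$ gives the \emph{mirror image} $\kappa^-$, and exchanges $\alpha$ with $\beta$.

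The map \eqref{rows} is a bijection from the signed partitions of height $m$ and rank $n$ to the bipartitions of $n$. To invert it, arrange the numbers
\[
2\alpha_p-4p+2m+1,\qquad2\beta_p-4p-2m+1\qquad(p\geq1)
\]
as $\xi_1\geq\xi_2\geq\cdots$. Then
\begin{equation}\label{symbol}
\mu_i=\xi_i+2i,\quad\text{except that }\mu_i=\mu_{i+1}=\xi_i+2i+1\text{ if }\xi_i=\xi_{i+1}.
\end{equation}
The entries coming from $\alpha$ give the down parts. One sees this by listing the parts in decreasing order, alternately down and up within each level, since each part changes the height by one. From now on we identify signed partitions with bipartitions.

\subsection{The Lusztig--Shoji equations}\label{LSsub}
We recall two results.

First, by \cite[\S\S11--13]{L84}, the series of the generalized Springer correspondence of $G$ are indexed by the $m\geq0$ such that the natural module has dimension $2n+\lfloor m^2\rfloor$ for some $n\geq0$. Here $\epsilon=1$ for symplectic groups and $\epsilon=0$ for orthogonal groups. The Springer series has $m=\half$, $1$, $0$ for $\Sp_{2n}$, $\SO_{2n+1}$, $\SO_{2n}$ respectively. For $m\neq0$ the relative Weyl group is the hyperoctahedral group $W_n$. The members of the series correspond to its characters $\chi_{(\alpha,\beta)}$, and Lusztig's rule for the Jordan type in terms of symbols is \eqref{symbol}.

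Second, put
\[
\Omega_{\iota\iota'}=\frac1{|W_n|}\sum_{w\in W_n}\frac{\chi_\iota(w)\chi_{\iota'}(w)}{\det(1-tw)},
\]
where the determinant is taken in the reflection representation. This matrix is unchanged if all $\chi_\iota$ are twisted by one linear character, so the usual differences of convention do not matter. If $\iota$ and $\kappa$ have underlying partitions $\lambda$ and $\mu$, write $\iota\succ\kappa$ when $\lambda'$ is lexicographically smaller than $\mu'$. This refines the closure order. By \cite[Theorems 24.4 and 24.8]{L86}, for $m\neq0$ the matrix $K=(K_{\iota\kappa})$ is the unique one such that
\begin{itemize}
\item[(LS1)] $K_{\iota\kappa}=\delta_{\iota\kappa}$ unless $\iota\succ\kappa$;
\item[(LS2)] $\Omega=KDK^T$ for a matrix $D$ with $D_{\kappa\kappa'}=0$ unless $\kappa,\kappa'$ have the same partition.
\end{itemize}
Existence and uniqueness of a solution hold for every $m$, by the Gram--Schmidt process, because $\Omega\equiv1\bmod t$.

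For $m=0$ we \emph{define} $K$ by (LS1) and (LS2). It gives the Green polynomials of $\SO_{2n}$ as follows. Put $f_\kappa=\sum_\iota K_{\iota\kappa}\chi_\iota$. Condition (LS2) says that the $f_\kappa$ with different partitions are orthogonal for the form $\sum_{w\in W_n}f(w)f'(w)\det(1-tw)$. The same sum over the subgroup $W'_n$ of type $D_n$ is half the pairing of $f_\kappa$ with $f_{\kappa'}+f_{(\kappa')^-}$. So the restrictions of the $f_\kappa$ to $W_n'$ are again orthogonal and unitriangular. By \cite{L86} they are the graded Springer characters of $\SO_{2n}$, added over the two classes when $\mu$ is very even. (The difference of those two characters solves the equations for $\GL_{n/2}$ with $t^2$ in place of $t$, so it is covered by \cite{KR}.)

\section{The claimed formula}\label{claim}

Call two paths \emph{adjacent} if their sequences satisfy $|h_j-h'_j|=\half$ for all $j$. A level is then orthogonal for one of them and symplectic for the other.

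\begin{definition}
Let $\kappa=(\mu,h,g)$ be a signed partition of height $m$. A \emph{chain for $\kappa$} is a sequence $\bnu$ of paths $(\nu^k,h^k)$, $0\leq k\leq N$, with $N\geq1$, such that
\begin{enumerate}
\item $(\nu^0,h^0)=(\mu,h)$ and $\nu^N=\emptyset$;
\item consecutive paths are adjacent;
\item $h^1_j=g_j$ whenever $j$ is orthogonal for $m$ and $r_j(\mu)>0$.
\end{enumerate}
\end{definition}

We write $m_k$, $n_k$, $\epsilon_k$, $r^k_j$, $a^k_j$, $Q^k_j$ for the data of the $k$th path. The \emph{word} of the chain has $k$th letter $x$ if $m_k=m_{k-1}-\half$, and $y$ if $m_k=m_{k-1}+\half$. The \emph{exponent} of that letter is $n_{k-1}-n_k$. For $0<k<N$ put
\begin{equation}\label{corner}
e^k_j=\begin{cases}1&\text{if $j$ is orthogonal for $m_k$ and }h^{k-1}_j=h^{k+1}_j,\\0&\text{otherwise.}\end{cases}
\end{equation}
The \emph{energy} of the chain is
\begin{equation}\label{energy}
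E(\bnu)=\half\sum_{0<k<N}\sum_jr^k_j\big(Q^k_j-Q^{k-1}_j+\epsilon_k-e^k_j\big).
\end{equation}

Now let $\iota=(\alpha,\beta)$ have the same rank as $\kappa$. Fix any $N_x\geq\ell(\alpha)$ and $N_y\geq\ell(\beta)$ with $|2m+N_y-N_x|\leq1$ and $N=N_x+N_y\geq1$. The sum in Theorem \ref{main} will not depend on this choice.

\begin{definition}
A chain has \emph{shape $\iota$} if its word is $y^{N_y}x^{N_x}$ and its exponents are $\beta_1,\dots,\beta_{N_y},\alpha_1,\dots,\alpha_{N_x}$. Put $s_k=1$ if $k=N_y$, and $s_k=0$ otherwise. The \emph{vacancy numbers} of the chain are
\begin{equation}\label{vacancy}
P^k_j=\half\big(Q^{k-1}_j+Q^{k+1}_j-2Q^k_j+e^k_j-\epsilon_k+s_kj\big)\qquad(0<k<N,\ j\geq1).
\end{equation}
The chain is \emph{admissible} if all $P^k_j\geq0$.
\end{definition}

The shape determines every $|\nu^k|$, so there are finitely many chains of shape $\iota$. We will see in Subsection \ref{onepath} that the $P^k_j$ are integers.

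\section{A combinatorial identity}\label{identity}

The purpose of this section is to show that the sums in Theorem \ref{main} satisfy (LS2). Everything rests on two properties of the sum over a single path of a chain, which we derive from an algebra of difference operators.

\subsection{The transfer operator}
Put $\langle P,a\rangle=t^{-aP}\qbin{P+a}{a}$. This is invariant under $t\mapsto t^{-1}$, and it satisfies Pascal's rule
\[
t^P\langle P,a\rangle=t^{P+a}\langle P-1,a\rangle+\langle P,a-1\rangle.
\]
On functions $G:\Z^2\to\Q(v)$ define
\begin{gather*}
(A_0G)(P,P')=v^PG(P,P'+1),\qquad(A_1G)(P,P')=v^{P'}G(P-1,P'),\\
(TG)(P,P')=\sum_{a\geq0}\langle P,a\rangle\,G(2P-P'+2a,P).
\end{gather*}
We apply $T$ only to functions supported in a half plane
\begin{equation}\label{support}
(l+1)P-lP'\leq c,\qquad l\geq0.
\end{equation}
The sum is then finite, and $TG$ is supported in \eqref{support} with $l+1$ in place of $l$ and the same $c$. The definitions and Pascal's rule give
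\begin{equation}\label{basic}
A_0A_1=tA_1A_0,\qquad TA_1=A_0T,\qquad tA_1TA_0=(A_0^2-1)T.
\end{equation}

The operators $A_0$ and $A_1$ are invertible. Put
\[
A_{-1}=t^{-1}A_1^{-1}(A_0^2-1),\qquad A_2=t^{-1}(A_1^2-1)A_0^{-1}.
\]
By \eqref{basic}, $TA_0=A_{-1}T$ and $TA_2=A_1T$. Expanding in $A_0$ and $A_1$ shows that
\[
C:=A_0^{-1}(A_1+t^{-1}A_{-1})=A_1^{-1}(A_2+t^{-1}A_0).
\]
Hence $A_0TC=T(A_2+t^{-1}A_0)=A_0CT$, so $TC=CT$. Define $A_n$ for all $n\in\Z$ by the first of the relations
\begin{equation}\label{recursion}
A_nC=A_{n+1}+t^{-1}A_{n-1},\qquad CA_n=t^{-1}A_{n+1}+A_{n-1},\qquad TA_{n+1}=A_nT.
\end{equation}
The other two hold for $n=0,1$, and so for all $n$. Replacing $v$ by $v^{-1}$ leaves $T$ unchanged and turns $A_n$ into operators $B_n$. These commute with $A_0$ and $A_1$, hence with $C$ and all $A_n$.

Let $\sigma$ be an involution commuting with these operators. From
$A_0^{-1}(A_{-1}+\sigma)=tC-(A_1-\sigma)A_0^{-1}$ we get
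\begin{equation}\label{pole}
(A_1+\sigma)A_0^{-1}(A_{-1}+\sigma)=t(A_1+\sigma)C-tA_2.
\end{equation}

Let $\cM$ be the space of functions $G$ which vanish for $P<0$ and for $P\gg0$, and such that $G(P,\cdot)$ is a linear combination of the functions $P'\mapsto v^{cP'}$ with $c\in\{-P,-P+2,\dots,P\}$. Let $\cM^+$ be the subspace where only $c=P$ occurs. Both contain $\mathbf 1(P,P')=\delta_{P,0}$. Put $\cM_l=T^l\cM$.

\begin{lemma}\label{gap}
The operators $A_n$, $B_n$ and $C$ preserve each $\cM_l$. Every $G\in\cM_l$ vanishes at all points with $P\leq-1\leq P'$.
\end{lemma}

\begin{proof}
Clearly $A_0^{\pm1}$ and $A_1$ preserve $\cM$. The operator $A_0^2-1$ multiplies $v^{cP'}$ by $t^{P+c}-1$, so it kills the term $c=-P$. It follows that $A_{-1}$ preserves $\cM$. Then so do $C$ and all $A_n$, and by symmetry all $B_n$. By \eqref{recursion} they preserve $\cM_l$.

Since $\langle-1,a\rangle=0$ for $a>0$, we have $(TG)(-1,-1)=G(-1,-1)$. So every element of $\cM_l$ vanishes at $(-1,-1)$. Apply this to $A_1^{-1-P}A_0^{P'+1}G$.
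\end{proof}

In the same way $\cM^+$ is preserved by $C$ and the $A_n$. It has the basis $C^n\mathbf 1$, $n\geq0$. We identify it with the symmetric Laurent polynomials $p=\sum p_d\zeta^d$, so that $\mathbf 1$ is $1$ and $vC$ is multiplication by $\zeta+\zeta^{-1}$. Put $U_n=(\zeta^{n+1}-\zeta^{-n-1})/(\zeta-\zeta^{-1})$. Since $A_{-1}\mathbf 1=0$ and $A_0\mathbf 1=\mathbf 1$, the second relation in \eqref{recursion} gives $A_n\mathbf 1=v^nU_n$. The first then gives
\begin{equation}\label{action}
A_np=v^n\sum_dp_d\,t^d\,U_{n+d}.
\end{equation}

\begin{lemma}\label{diagonal}
For $X\in\cM$ and $P\in\Z$, the value $(T^JX)(P,P)$ is independent of $J\gg0$. Call it $\ev_X(P)$. Then $\ev_X(-2-P)=-\ev_X(P)$. Moreover $(T^JU_n)(P,P)=\delta_{P,n}$ whenever $P\geq0$ and $0\leq n\leq2J$.
\end{lemma}

\begin{proof}
By \eqref{support}, $(T^JX)(P+2a,P)=0$ for $a\geq1$ and $J\gg0$. This gives the first claim. We have
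\[
(vCG)(P,P)=G(P-1,P-1)+G(P+1,P+1)-t^{-P-1}G(P+1,P-1),
\]
so $\ev_{vCX}(P)=\ev_X(P-1)+\ev_X(P+1)$. By Lemma \ref{gap}, $\ev_X(-1)=0$ for all $X$. Induction on $d$ now gives $\ev_X(-1+d)+\ev_X(-1-d)=0$ for all $X$.

Since $\ev_{\mathbf 1}(P)=\delta_{P,0}$ for $P\geq0$, we get $\ev_{\mathbf 1}(P)=\delta_{P,0}-\delta_{P,-2}$. Hence $\ev_{U_n}(P)=\delta_{P,n}-\delta_{P,-n-2}$. Finally $U_n$ is supported on $P\leq n$. So for $P\geq0$, \eqref{support} shows that the stable value is reached once $2J\geq n$.
\end{proof}

\subsection{The sum over one path}\label{onepath}
Fix the following data:
\begin{itemize}
\item a height $m$, and two paths $(\nu^\pm,h^\pm)$ of heights $m^\pm$ and ranks $n^\pm$, with $|m^\pm-m|=\half$ and $|h_j^+-h_j^-|\leq1$ for all $j$;
\item a partition $\pi$;
\item a function $\Phi(h)=\prod_j\Phi_j(h_j)$, where $j$ runs over the levels which are symplectic for $m$ and occur as parts of $\nu^-$ or $\nu^+$.
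\end{itemize}
Put $s=1$ if $m^-=m^+$, and $s=0$ otherwise. Define $e_j$ from $h^-$ and $h^+$ as in \eqref{corner}, and put $e_0=\epsilon$. For $j\geq0$ let
\[
f(j)=\half\big(Q_j(\nu^-)+Q_j(\nu^+)+e_j-\epsilon\big),\qquad f'(j)=Q_j(\pi)+\half sj.
\]
For a path $(\nu,h)$ of height $m$ adjacent to both given paths, put $P_j=f(j)+f'(j)-Q_j(\nu)$ and
\[
\wt(\nu,h)=\Phi(h)\;t^{\frac12\sum_jr_j(Q_j(\nu)-2f(j))}\prod_j\qbin{P_j+a_j}{a_j}.
\]

Let $\theta_l=2f(l)-f(l-1)-f(l+1)$, and let $\theta_l'=r_l(\pi)$ be the same expression for $f'$. With $r^*_l=r_l(\nu^-)+r_l(\nu^+)$, we have
\[
\theta_l=\begin{cases}\half r^*_l+e_l&\text{if $l$ is orthogonal,}\\ \half(r^*_l-e_{l-1}-e_{l+1})&\text{if $l$ is symplectic.}\end{cases}
\]
These are integers, because each unpaired part of $\nu^\pm$ changes the parity of $h^+-h^-$. So $\theta_l\geq0$, with one exception: $\theta_l=-1$ if $l$ is symplectic, $r_l^*=0$ and $e_{l-1}=e_{l+1}=1$. We have $P_0=0$ and
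\begin{equation}\label{step}
P_{l-1}=2P_l-P_{l+1}+2a_l-(\theta_l-d_l+\theta'_l).
\end{equation}
If $J$ is a large orthogonal level and $\nu$ has rank $n$, then
\begin{equation}\label{top}
P_J=P_{J+1}=|\pi|+n^-+n^+-2n+\begin{cases}0&\text{if }s=0,\\J/2\mp m^-&\text{if }s=1,\ m=m^-\pm\half.\end{cases}
\end{equation}
This is an integer, so all $P_j$ are integers by \eqref{step}.

We now write the weight as a product over levels. Replacing $\qbin{P_j+a_j}{a_j}$ by $t^{a_jP_j}\langle P_j,a_j\rangle$ changes the power of $v$ in $\wt$ to $\sum_jr_j(f'(j)-f(j))-\sum_jd_jP_j$. For $j\leq J$,
\[
f(j)=\sum_{l\leq J}\theta_l\min(j,l)+j\big(f(J+1)-f(J)\big),
\]
and likewise for $f'$. Since $Q_l(\nu)=f(l)+f'(l)-P_l$, we obtain
\begin{equation}\label{local}
\wt(\nu,h)=c\;v^{s|\nu|}\,\Phi(h)\prod_{l=1}^Jv^{(\theta_l-d_l-\theta_l')P_l}\langle P_l,a_l\rangle.
\end{equation}
Here $c$ is a power of $v$ which depends only on $J$, $\pi$ and the paths $(\nu^\pm,h^\pm)$.

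Let $G_l(P_l,P_{l+1})$ be the sum of the factors of \eqref{local} at levels $\leq l$, including the $\Phi_j$. The sum is over all $a_j,d_j,h_j$ with $j\leq l$, subject to \eqref{step} and $P_0=0$. We view $G_l$ as a vector indexed by the one or two possible values of $h_{l+1}$. When there are two, let $\sigma$ exchange them. At an orthogonal level, $d_l=1$ is possible only if $e_l=1$. Therefore
\begin{equation}\label{transfer}
G_l=\begin{cases}A_0^{\theta_l-e_l}(A_0+\sigma)^{e_l}B_0^{\theta_l'}\,TG_{l-1}&\text{if $l$ is orthogonal,}\\ \Phi_l\,A_0^{\theta_l}B_0^{\theta'_l}\,TG_{l-1}&\text{if $l$ is symplectic.}\end{cases}
\end{equation}
Here $\Phi_l$ is a constant matrix which also imposes adjacency. It is the identity if $r^*_l=0$. The initial vector $G_0$ has entry $\mathbf 1$ at each height $h_1$ with $|h_1|\leq\half$. We use the notation $\cM_l$ also for vectors with entries in $\cM_l$.

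\begin{lemma}\label{regular}
We have $G_l\in\cM_l$, unless $\theta_l=-1$, in which case $A_0G_l\in\cM_l$. If $e_l=1$, then $G_l$ lies in
\[
\cD_l=A_1\cM_l+(A_0+\sigma)\cM_l.
\]
If $\pi=\emptyset$, the same holds with $\cM^+$ in place of $\cM$.
\end{lemma}

\begin{proof}
We use induction on $l$. If $e_0=1$, then $G_0$ is $A_0+\sigma$ applied to a vector with the single non-zero entry $\mathbf 1$. The space $\cD_l$ is contained in $\cM_l$ and is stable under $A_0$ and all $B_n$. So by \eqref{transfer} and Lemma \ref{gap}, the only case to consider is $\theta_{l-1}=-1$. Then $e_{l-2}=e_l=1$ and $\Phi_{l-1}$ is the identity. The operators $B_n$ can be moved to the right, so it suffices to show that $R=(A_0+\sigma)TA_0^{-1}T$ maps $\cD_{l-2}$ into $\cD_l$. By \eqref{recursion} and \eqref{pole},
\begin{equation}\label{twostep}
RA_1=(A_0+\sigma)T^2,\qquad R(A_0+\sigma)=\big(t(A_0+\sigma)C-tA_1\big)T^2.
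\end{equation}
This proves the lemma.
\end{proof}

\begin{proposition}\label{cancel}
Fix the rank of $\nu$, a level $i\geq1$, and the $r_j$ and $h_j$ for $j>i$. These determine $P_j$ for $j\geq i$. If $P_i<0\leq P_{i+1}$, then the sum of $\wt(\nu,h)$ over the remaining data is zero.
\end{proposition}

\begin{proof}
The first claim holds because $Q_j(\nu)=|\nu|-\sum_{l>j}(l-j)r_l$. The sum is a multiple of an entry of $G_i(P_i,P_{i+1})$. By Lemma \ref{regular}, this is a multiple of an entry of $G(P_i,P_{i+1})$ or of $G(P_i,P_{i+1}-1)$, for some $G\in\cM_i$. Both vanish by Lemma \ref{gap}.
\end{proof}

For the second property we need Hua's identity \cite{Hua} (see also \cite{War}). For partitions $\pi^1,\dots,\pi^{N-1}$ put $\mathcal Q(\pi)=\sum_k(\pi^k,\pi^k)-\sum_k(\pi^k,\pi^{k+1})$. With $\tau$ replaced by $\tau^{-1}$, the identity reads
\begin{equation}\label{hua}
\sum_{\pi^1,\dots,\pi^{N-1}}\tau^{-\mathcal Q(\pi)}\prod_k\frac{w_k^{|\pi^k|}}{\prod_j\prod_{i=1}^{r_j(\pi^k)}(1-\tau^{-i})}=\prod_{k\leq l}(w_kw_{k+1}\cdots w_l)_\infty .
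\end{equation}
It is an identity of power series in the $w_k$ with coefficients in $\Q(\tau)$.

It is used as follows. Expand each binomial coefficient of a chain by \eqref{binom}, with summation indices $b^k_j$. Let $\pi^k$ be the partition with multiplicities $b_j^k$. Let $\tilde\bnu$ be the chain obtained by deleting $b^k_j$ pairs of parts $j$ from $\nu^k$, keeping the heights. Substituting into \eqref{energy} and \eqref{vacancy} gives
\begin{equation}\label{split}
E(\bnu)+2\sum_{k,j}b^k_jP^k_j=E(\tilde\bnu)-2\mathcal Q(\pi)+\sum_ks_k|\pi^k|.
\end{equation}
So the sums over $\tilde\bnu$ and over $\pi$ separate, and the second is given by \eqref{hua}.

\begin{proposition}\label{reflect}
Take $\pi=\emptyset$, and put
\[
Z^m(z)=\sum_{(\nu,h)}\Phi(h)\,\frac{t^{\frac12\sum_jr_j(Q_j(\nu)-2f(j))}}{\prod_j(\tau)_{a_j}}\,z^{n(\nu)},\qquad F^m(z)=(t^{2-s}z)_\infty\,Z^m(z).
\]
Then $F^m$ is a polynomial, and $z^{n^-+n^+}F^m(z^{-1})=F^{m^*}(z)$, where $m^*=m^-+m^+-m$.
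\end{proposition}

\begin{proof}
The computation \eqref{split} for a single path gives
\[
S^m(z):=\sum_{(\nu,h)}\wt(\nu,h)z^{n(\nu)}=(t^sz)_\infty Z^m(z).
\]
By \eqref{local}, the coefficient of $z^n$ in $S^m$ is $c\,v^{s|\nu|}$ times the entry at height $m$ of $G_J(P,P)$. Here $J$ is a large orthogonal level and $P$ is given by \eqref{top}. This remains true for $n<0$, where both sides are empty sums.

Suppose $s=0$. Then $m^*=m$ and $S^m=(1-z)F^m$. For large $J$ we have $G_J=T^JX$ with a fixed $X\in\cM$. So the coefficient of $z^n$ is $c\cdot\ev_X(n^-+n^+-2n)$, with $c$ independent of $J$. Lemma \ref{diagonal} gives $z^{n^-+n^++1}S^m(z^{-1})=-S^m(z)$, as required.

Suppose $s=1$. Then $S^m=F^m$. Beyond the parts of $\nu^\pm$, every pair of levels acts by the operator $R$ of \eqref{twostep}. By Lemma \ref{regular} and the first formula in \eqref{twostep}, for large $J$ the vector $G_J$ is a fixed finite sum of terms
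\[
R^r(A_0+\sigma)T^lp,\qquad J=l+2r,
\]
where $p\in\cM^+$ is placed at one of the two heights. By \eqref{twostep} and induction on $r$, such a term equals
\[
T^J\big(v^r(A_J+\sigma)U_rp-v^{r+1}A_{J+1}U_{r-1}p\big)=T^J\big(A_{l+r}p+v^r\sigma U_rp\big).
\]
The last equality follows from the first relation in \eqref{recursion}.

Write $P=J/2+\Delta$. Then $|\nu|=f(J)-\Delta$. Passing from $(m,n)$ to $(m^*,n^-+n^+-n)$ changes $\Delta$ to $-\Delta$, by \eqref{top}. For $r$ large, \eqref{action} and Lemma \ref{diagonal} show that the two entries of the term at $(P,P)$ are
\[
v^{r+2\Delta}\,p_{\Delta-l/2}\qquad\text{and}\qquad v^r\,p_{\Delta+l/2}.
\]
Multiply both by $v^{-\Delta}$. Since $p_d=p_{-d}$, the results are exchanged by $\Delta\mapsto-\Delta$. This is the claimed symmetry. It also shows that $F^m$ has no terms of degree greater than $n^-+n^+$.
\end{proof}

\subsection{Symmetry and orthogonality}\label{symsub}
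Fix $\kappa$ and an arbitrary word of length $N$ with $N_x$ letters $x$ and $N_y$ letters $y$, where $|2m+N_y-N_x|\leq1$. Attach a variable $z_k$ to the $k$th letter. Put $s_{ij}=0$ if the $i$th and $j$th letters agree, and $s_{ij}=1$ otherwise. Summing over all chains for $\kappa$ with this word, define
\[
Z_\kappa=\sum_{\bnu}\frac{t^{E(\bnu)}}{\prod_{0<k<N}\prod_j(\tau)_{a^k_j}}\prod_{k=1}^Nz_k^{n_{k-1}-n_k},\qquad F_\kappa=Z_\kappa\prod_{i<j}(t^{2-s_{ij}}z_j/z_i)_\infty .
\]
Each is $z_1^{n}$ times a power series in the ratios $z_{k+1}/z_k$, where $n$ is the rank of $\kappa$.

\begin{proposition}\label{symmetric}
The series $F_\kappa$ is a polynomial of degree $n$. It is symmetric in the variables attached to $x$, and in those attached to $y$, and it does not depend on the order of the letters. These polynomials are the specializations of a single symmetric function $F_\kappa(X;Y)$ in two sets of variables. If $\mu=\emptyset$, then $F_\kappa=1$.
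\end{proposition}

\begin{proof}
Fix $0<k<N$ and all paths except the $k$th. The sum over the $k$th path is a multiple of a series $Z^{m_k}(z_{k+1}/z_k)$. The terms of $E$ involving $e_j^{k\pm1}$, and the conditions $h^1_j=g_j$, make up the function $\Phi$. Replacing $n_k$ by $n_{k-1}+n_{k+1}-n_k$ exchanges the exponents of $z_k$ and $z_{k+1}$.

So by Proposition \ref{reflect}, the series $Z_\kappa\cdot(t^{2-s_{k,k+1}}z_{k+1}/z_k)_\infty$ has two properties. It has finitely many terms of given degrees in the ratios other than $z_{k+1}/z_k$. And exchanging $z_k$ with $z_{k+1}$, together with their letters, turns it into the corresponding series for the new word. The product of the remaining factors of $F_\kappa$ has the same two properties, so $F_\kappa$ has them too. The exponent of $z_N$ is never negative. Hence no exponent is negative.

If $|m_{N-1}|\leq\half$, then setting $z_N=0$ forces $\nu^{N-1}=\emptyset$ and gives the polynomial for the shorter word. This proves the compatibility as $N_x$ and $N_y$ vary. If $\mu=\emptyset$, choose a word with all $|m_k|\leq\half$. The constant term then comes from the chain of empty paths, so it is $1$.
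\end{proof}

Define $M_{\iota\kappa}$ as the coefficient of the product of Schur functions $s_\alpha(X)s_\beta(Y)$ in $F_\kappa$, where $\iota=(\alpha,\beta)$. Proposition \ref{positive} will show that this agrees with the notation of the introduction. Negating all heights in a chain shows that
\begin{equation}\label{mirror}
M_{\iota^-\kappa^-}=M_{\iota\kappa}.
\end{equation}

If $\kappa=(\mu,h,g)$ and $\kappa'=(\mu,h,g')$ have the same path, put
\[
D_{\kappa\kappa'}=\frac{\prod_{j:\,g_j\neq g'_j}t^{a_j}}{\prod_j(\tau)_{a_j}}.
\]
Otherwise put $D_{\kappa\kappa'}=0$. The condition $g_j\neq g'_j$ forces $r_j=2a_j>0$, so $D\equiv1\bmod t$.

\begin{proposition}\label{orthogonal}
For signed partitions of height $m$ and rank $n$,
\[
\sum_{\kappa,\kappa'}t^{c_\mu}M_{\iota\kappa}D_{\kappa\kappa'}M_{\iota'\kappa'}=t^n\,\Omega_{\iota\iota'}.
\]
\end{proposition}

\begin{proof}
Take a word leading from height $m$ to height $0$. Precede it by the same word read backwards with $x$ and $y$ exchanged. Consider the chains with this long word which start at the empty path of height $0$.

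Cut such a chain at its middle path $(\mu,h)$. Its two neighbors determine signs $g$ and $g'$, so we obtain a chain for $\kappa=(\mu,h,g)$ and a chain for $\kappa'=(\mu,h,g')$. The energy is the sum of their energies and of $\half\sum_jr_j(Q_j(\mu)+\epsilon-e_j)$. By \eqref{cent}, the middle path therefore contributes $t^{c_\mu}D_{\kappa\kappa'}$.

The variables of the reversed half are the inverses of its own variables $z'_k$. By Proposition \ref{symmetric}, the series $Z$ of the long word is $\prod_{i<j}(t^{2-s_{ij}}z_j/z_i)_\infty^{-1}$. Cancel the factors internal to each half. Summing over all ranks, we are left with
\[
\sum_{\kappa,\kappa'}t^{c_\mu}D_{\kappa\kappa'}F_\kappa(X;Y)F_{\kappa'}(X';Y')=\prod_{i,j}\frac1{(tx_ix'_j)_\infty(ty_iy_j')_\infty(t^2x_iy'_j)_\infty(t^2y_ix'_j)_\infty}.
\]
Let $p_k^\pm=p_k(X)\pm p_k(Y)$, where $p_k$ now denotes a power sum, and define $p_k'^\pm$ in the same way from $X',Y'$. The logarithm of the right hand side is
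\[
\sum_{k\geq1}\frac{t^k}{2k}\Big(\frac{p^+_kp_k'^+}{1-t^k}+\frac{p^-_kp_k'^-}{1+t^k}\Big).
\]
A positive or negative $k$-cycle of $w\in W_n$ contributes $1-t^k$ or $1+t^k$ to $\det(1-tw)$. So the Frobenius formula for $W_n$ \cite[Chapter I, Appendix B]{Mac} identifies the Schur coefficients of the right hand side with $t^n\Omega_{\iota\iota'}$.
\end{proof}

\subsection{The inadmissible chains cancel}

\begin{proposition}\label{positive}
We have
\[
M_{\iota\kappa}=\sum_{\bnu}t^{E(\bnu)}\prod_{k,j}\qbin{P^k_j+a^k_j}{a^k_j},
\]
whether $\bnu$ runs over all chains for $\kappa$ of shape $\iota$, or only over the admissible ones.
\end{proposition}

\begin{proof}
First sum over all chains with word $y^{N_y}x^{N_x}$, with arbitrary exponents recorded by the $z_k$. Apply \eqref{split}, and \eqref{hua} with $w_k=t^{s_k}z_{k+1}/z_k$. For this word $s_i+\dots+s_{j-1}=s_{ij}$. So the result is
\[
Z_\kappa\prod_{i<j}(t^{s_{ij}}z_j/z_i)_\infty=F_\kappa\prod_{i<j,\ s_{ij}=0}(1-z_j/z_i).
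\]
The coefficient of the monomial with exponents $\beta,\alpha$ is $M_{\iota\kappa}$. This proves the first statement.

Let $\Sigma_i$ be the sum over the chains of shape $\iota$ with $P^k_j\geq0$ for all $k$ and all $j>i$. Since $\alpha$ and $\beta$ are partitions, \eqref{top} shows that $\Sigma_i$ is the full sum for large $i$. The admissible sum is $\Sigma_0$. So it suffices to prove $\Sigma_i=\Sigma_{i-1}$.

Fix the $r^k_j$ and $h^k_j$ for all $k$ and all $j>i$. This determines every $P^k_j$ with $j\geq i$. Suppose that those with $j>i$ are non-negative, and that $P^k_i<0$ for some $k$. We must show that the sum over the remaining data vanishes.

Fix also all paths except the $k$th. Expand the binomial coefficients of the paths $k\pm1$ by \eqref{binom}, and fix the indices $b^{k\pm1}_j$ (taken to be zero for the paths $0$ and $N$). Let $\nu^\pm$ be $\nu^{k\pm1}$ with $b^{k\pm1}_j$ pairs of parts $j$ deleted. Let $\pi$ have multiplicities $b^{k-1}_j+b^{k+1}_j$. The factor $\tau^{b_j^{k\pm1}P_j^{k\pm1}}$ depends on the $k$th path only through $t^{b_j^{k\pm1}(Q^k_j+e_j^{k\pm1})}$. This cancels the contribution of the deleted pairs to the terms of $E$ involving the $k$th path. In particular $e_j^{k\pm1}$ now matters only at levels which are parts of $\nu^\pm$.

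Hence, as a function of the $k$th path, the summand is a constant multiple of a weight $\wt(\nu^k,h^k)$ as in Subsection \ref{onepath}, with $P_j=P^k_j$. Its sum vanishes by Proposition \ref{cancel}.
\end{proof}

\section{An inductive argument}\label{induction}

It remains to prove (LS1). We do this by bounding the length of the partition of $\iota$, and removing a first column when the bound is attained.

\subsection{Descending paths}
For a path of height $m$ put
\[
V=\half\big(\ell(\nu)-m\big)+\tfrac14\epsilon.
\]
This is the number of up parts, increased by $\half$ if $h_1=-\half$. Call the path \emph{descending} if $V=0$. In that case $m\geq0$, and the path has $\lfloor m\rfloor$ parts, all unpaired and down. They are
\[
j_p=2\gamma_p+2m-2p+1\qquad(1\leq p\leq\lfloor m\rfloor)
\]
for a partition $\gamma$ with at most $\lfloor m\rfloor$ rows. We denote this path by $[\gamma,m]$. Its bipartition is $(\gamma,\emptyset)$, and $h_j=m-\nu'_j$. So $[\gamma^+,m+\half]$ and $[\gamma,m]$ are adjacent exactly when
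\begin{equation}\label{interlace}
\gamma^+_1\geq\gamma_1\geq\gamma^+_2\geq\gamma_2\geq\cdots.
\end{equation}

\begin{lemma}\label{tail}
Suppose that the paths $k_0,\dots,N$ of a chain with word $y^{N_y}x^{N_x}$ are descending paths $[\gamma^k,m_k]$, where $k_0\geq N_y$. Then $P^k_j\geq0$ for all $k>k_0$ and all $j$ if and only if $\gamma^{k+1}$ is $\gamma^k$ without its first row, for all $k_0\leq k<N$.
\end{lemma}

\begin{proof}
Assume the inequalities, and use downward induction on $k$. If $m_{k+1}\leq\half$, then $\gamma^{k+1}=\emptyset$ and $\gamma^k$ has at most one row, so there is nothing to prove. Otherwise let $j$ be the largest part of $\nu^{k+1}$. Then $e^{k+1}_j=1$, and the only larger part in $\nu^k$ or $\nu^{k+2}$ is the largest part of $\nu^k$. Hence
\[
P^{k+1}_j=|\gamma^k|+|\gamma^{k+2}|-2|\gamma^{k+1}|-\gamma^k_1+\gamma^{k+1}_1=|\gamma^k|-\gamma^k_1-|\gamma^{k+1}|,
\]
by the induction hypothesis. By \eqref{interlace}, this is non-negative only if $\gamma^{k+1}_p=\gamma^k_{p+1}$ for all $p$.

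Conversely, assume the condition on rows. Let $j_1>j_2>\cdots$ be the parts of $\nu^k$, where $k>k_0$, and let $j_0$ be the largest part of $\nu^{k-1}$. The other parts of $\nu^{k-1}$ are the positive numbers $j_p-1$. If $\nu^k\neq\emptyset$, the parts of $\nu^{k+1}$ are the $j_p+1$ with $p\geq2$, and one more part $1$ when $\epsilon_k=1$. For $j\leq j_1$ we have $e_j^k=1$ exactly when $j$ is a part of $\nu^k$. Substituting in \eqref{vacancy} gives $P^k_j=0$ for $j\leq j_1$, and
\[
2P^k_j=\min(j,j_0)-j_1-1+e^k_j\geq0\qquad\text{for }j>j_1.
\]
The last formula also holds when $\nu^k=\emptyset$, with $j_1=0$.
\end{proof}

\subsection{Removing a column}
Call a signed partition \emph{low} if $g_1$ is undefined or equal to $-\half$. Every signed partition is low or has a low mirror image.

In a low signed partition all the rows $j/2-g_j$ are positive. Indeed, since $|h_i|\leq i/2$, the equality $g_j=j/2$ would force $g_i=i/2$ for all $i\leq j$. So $\ell(\alpha)$ is the number of down parts. As $h_1=-\epsilon/2$, this gives
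\begin{equation}\label{low}
\ell(\alpha)=m+V.
\end{equation}

For $\kappa$ low, define $\bar\kappa$ by deleting the first column of $\mu$ and putting $\bar h_j=h_{j+1}+\half$ and $\bar g_j=g_{j+1}+\half$. This is a signed partition of height $m+\half$. By \eqref{rows}, its bipartition is obtained by deleting the first column of $\alpha$. A low $\kappa$ is determined by $\bar\kappa$ and $\ell(\mu)$.

\begin{proposition}\label{triangular}
If $M_{\iota\kappa}\neq0$, then $\iota\succ\kappa$ or $\iota=\kappa$. Moreover $M_{\kappa\kappa}(1)\leq1$.
\end{proposition}

\begin{proof}
We use induction on $|\mu|$, for all $m$ at once. The case $\mu=\emptyset$ is in Proposition \ref{symmetric}. By \eqref{mirror} we may assume that $\iota=(\alpha,\beta)$ is low. Let $\lambda$ be its partition. Take the smallest $N_x\geq\ell(\alpha)$ and $N_y\geq\ell(\beta)$ with $N_x-N_y=2m$. Consider an admissible chain of shape $\iota$, and write $V^k$ for the invariant $V$ of its $k$th path.

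\vspace{1mm}
\emph{Step 1: the length bound.} Since $m_{k-1}+m_{k+1}-2m_k=-s_k$, formula \eqref{vacancy} gives
\begin{equation}\label{convex}
V^{k-1}+V^{k+1}-2V^k=P^k_1+\half(1-\epsilon_k-e^k_1)\geq0.
\end{equation}
The $V^k$ are non-negative half-integers, and $V^N=0$. Let $k_0$ be the first index with $V^{k_0}=0$. By convexity, $V^k=0$ for all $k\geq k_0$, and $V^{k-1}-V^k\geq\half$ for $1\leq k\leq k_0$. So $k_0\leq2V^0$.

We claim that $k_0\geq N_y$. If $N_x=\ell(\alpha)$, then the path $N-1$ has height $\half$ and positive rank, or it has height $-\half$. It is not descending, so $k_0=N$. Otherwise $N_y=\ell(\beta)$. If $k_0<N_y$, then \eqref{interlace} applied to the paths $N_y-1$ and $N_y$ gives $\beta_{N_y}\leq0$, a contradiction.

Let $[\gamma,m_{k_0}]$ be the path $k_0$. By Lemma \ref{tail}, it determines the rest of the chain, and the exponents of the letters after it are the rows of $\gamma$. If $k_0=0$, it follows that $\iota=\kappa$, that the chain is unique, and that its binomial coefficients are $1$. We are then done, so assume $k_0>0$. As $m_{k_0}=m+N_y-k_0/2$, we have
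\[
\ell(\alpha)\leq(k_0-N_y)+\lfloor m_{k_0}\rfloor\leq m+k_0/2\leq m+V^0.
\]
By \eqref{low} applied to $\iota$, this says that $\ell(\lambda)\leq\ell(\mu)$. If the inequality is strict, then $\iota\succ\kappa$.

\vspace{1mm}
\emph{Step 2: the case of equality.} Suppose $\ell(\lambda)=\ell(\mu)$. Then $m_{k_0}$ is an integer, $\gamma$ has exactly $m_{k_0}$ non-zero rows, and $V^k=(k_0-k)/2$ for $k\leq k_0$. Hence every path $k<k_0$ with $\epsilon_k=1$ has $h^k_1=-\half$. In particular $\kappa$ is low. By \eqref{convex}, $P^k_1=0$ for $0<k\leq k_0$, $k<N$. We also have $e^k_1=1-\epsilon_k$ for $0<k<k_0$, and $e^{k_0}_1=0$ if $k_0<N$.

We build a chain for $\bar\kappa$ with the same word. For $k\leq k_0$, delete the first column of $\nu^k$ and use the heights $h^k_{j+1}+\half$. These are paths, since $h^k_2=-\half$ when $\epsilon_k=1$, and $h^k_2\in\{0,-1\}$ when $\epsilon_k=0$. The path $k_0$ becomes $[\bar\gamma,m_{k_0}+\half]$, where $\bar\gamma$ is $\gamma$ without its first column. After it, take the descending paths obtained by deleting the rows of $\bar\gamma$ one at a time. The chain ends at height $\half$.

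For $k\leq k_0$ the rank of the $k$th path has decreased by $V^k+m_k$. This number is unchanged across a letter $y$ and drops by $1$ across a letter $x$. So the new chain has shape $\bar\iota$.

Let $\bar P^k_j$ be its vacancy numbers. For $0<k<k_0$, the relation $e^k_1=1-\epsilon_k$ and \eqref{vacancy} give $\bar P^k_j=P^k_{j+1}-P^k_1=P^k_{j+1}$. The same holds for $k=k_0<N$. There, the new path $k_0+1$ is the old one without its first column and with one additional part $1$, and this part compensates for $e_1^{k_0}=0$. For $k>k_0$ we have $\bar P^k_j\geq0$ by Lemma \ref{tail}. So the new chain is admissible.

The two chains have the same product of binomial coefficients, because $P^k_1=0$ and descending paths have no pairs. The old chain can be recovered from the new one, because $k_0$ and the $V^k$ are determined by $\kappa$. By Proposition \ref{positive},
\[
M_{\iota\kappa}(1)\leq M_{\bar\iota\bar\kappa}(1).
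\]
By induction, either $\bar\iota\succ\bar\kappa$, or $\bar\iota=\bar\kappa$ and the right hand side is at most $1$. In the first case $\iota\succ\kappa$. In the second, $\iota=\kappa$, since both are low and have the same length.
\end{proof}

\subsection{Concluding Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\widetilde K_{\iota\kappa}=t^{(c_\mu-n)/2}M_{\iota\kappa}$. By Proposition \ref{positive}, this is the right hand side of the theorem. It is a Laurent polynomial in $v$ with non-negative integer coefficients. Proposition \ref{orthogonal} says that $\Omega=\widetilde KD\widetilde K^T$, which is (LS2).

The matrices $\Omega$ and $D$ are power series in $t$ congruent to $1$ modulo $t$, and $D$ has non-negative coefficients. So the diagonal entries of this equation show that no negative power of $v$ occurs in $\widetilde K$. Thus $\widetilde K(0)$ is defined and $\widetilde K(0)\widetilde K(0)^T=1$.

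By Proposition \ref{triangular}, $\widetilde K$ is triangular. So each $\widetilde K_{\kappa\kappa}$ has a non-zero constant term. Since $\widetilde K_{\kappa\kappa}(1)\leq1$, we get $\widetilde K_{\kappa\kappa}=1$. Together with Proposition \ref{triangular}, this is (LS1). By the uniqueness in Subsection \ref{LSsub}, $\widetilde K=K$.
\end{proof}

\section{An explicit example: the case of $\Sp_4$}\label{example}

Take the Springer series $m=\half$. First let $\mu=(1^{2n})$, and consider the word $yx$. A chain is then a single orthogonal partition $\nu=\nu^1$, whose heights lie in $\{0,1\}$ and are determined by $\nu$. We have $e_j=1$ for all odd $j$, so
\[
P_j=n+\lceil j/2\rceil-Q_j(\nu),\qquad E=\half\sum_jr_j\big(Q_j(\nu)-2n-e_j\big).
\]
Let $n=2$, so that $(c_\mu-n)/2=4$.
\begin{itemize}
\item For $\iota=((1),(1))$ we have $|\nu|=3$. Both $(3)$ and $(1,1,1)$ are admissible, with energies $-1$ and $-3$, and all binomial coefficients are $1$. So $K_{\iota\kappa}=t^3+t$.
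\item For $\iota=(\emptyset,(2))$ the only chain is $\nu=(1)$, with energy $-2$.
\item For $\iota=((2),\emptyset)$ we may use the word $x$, which has one chain, of energy $0$.
\item For $\iota=((1,1),\emptyset)$ and the word $xx$, the only admissible chain has $\nu^1=(1,1)$ and energy $-2$.
\item For $\iota=(\emptyset,(1,1))$ and the word $yyxx$, the only chain is $(1^4),(1^3),(2),(1),\emptyset$, with energy $-4$.
\end{itemize}
The other classes are treated in the same way. We obtain the following matrix $K$, in which the two signed partitions on $(2,2)$ are distinguished by the value of $g_2$.
\[
\begin{array}{c|ccccc}
&(4)&(2,2),\ g_2=0&(2,2),\ g_2=1&(2,1,1)&(1^4)\\\hline
((2),\emptyset)&1&t&0&t^2&t^4\\
((1),(1))&0&1&0&t&t+t^3\\
(\emptyset,(2))&0&0&1&0&t^2\\
((1,1),\emptyset)&0&0&0&1&t^2\\
(\emptyset,(1,1))&0&0&0&0&1
\end{array}
\]
These are the known Green polynomials of $\Sp_4$.

A non-trivial binomial coefficient appears for $\mu=(1^6)$ and $\iota=((2),(1))$, where $|\nu|=5$. The partitions $(2,2,1)$ and $(1^5)$ are inadmissible. The partition $(5)$ has energy $-1$. The partition $(3,1,1)$ has energy $-5$, with $P_1=1$ and $a_1=1$. Hence
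\[
M_{\iota\kappa}(q^{-1})=q+q^5(1+q^{-2})=q+q^3+q^5,
\]
which is the fake degree of the reflection representation of $W_3$.

\end{document}
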